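\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}

\title{\textbf{Du Bois singularities from a single prime}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notations}[definition]{Notations}
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem (cf. Theorem~\ref{main})}
\newtheorem*{counter*}{Theorem (cf. Theorem~\ref{counter})}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\OO{\mathcal O}
\def\mm{\mathfrak m}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
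\def\bb{\mathfrak b}
\def\la{\longrightarrow}
\def\se{\subseteq}
\def\DB{\underline{\Omega}^0}
\def\dR{\mathrm{dR}}
\def\et{\mathrm{\acute et}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\newcommand\tbs[1]{\textsl{\textbf{#1}}}

\begin{document}

\begin{abstract}
Let $X$ be a flat scheme of finite type over a discrete valuation ring of characteristic zero with finite residue field. We prove that if the special fiber is $F$-pure, or just $F$-anti-nilpotent, at a point $x$, then the generic fiber is Du Bois at every point specializing to $x$. No normality, Cohen--Macaulay or $\Q$-Gorenstein hypothesis is needed. We also show that $F$-injectivity is not enough: there is a finitely generated domain $A\supseteq\Z$ for which $A/2A$ is $F$-injective and the conclusion fails.
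\end{abstract}

\maketitle

\section{Introduction}

In what follows $V$ is a discrete valuation ring of characteristic zero with uniformizer $t$, fraction field $K$ and finite residue field $k=\F_q$ of characteristic $p$. The basic case is $V=\Z_{(p)}$.

Schwede proved in \cite{Sch} that a singularity of characteristic zero is Du Bois when a dense set of its reductions to positive characteristic are $F$-injective, for instance $F$-pure. This involves infinitely many primes. The problem studied here is whether one prime is enough: does an $F$-pure, or an $F$-injective, special fiber force the generic fiber of a flat $V$-scheme to be Du Bois? A positive answer is known in three cases, all by perfectoid methods.
\begin{itemize}
\item The special fiber is $F$-rational. Then the generic fiber has rational singularities, by Ma and Schwede \cite{MS}.
\item The special fiber is normal and $F$-pure, and the total space is $\Q$-Gorenstein. Then the generic fiber is log canonical, by Sato and Takagi \cite{ST}, hence Du Bois \cite{KK10}.
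\item The special fiber is an $F$-pure local complete intersection, by Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{seven}.
\end{itemize}
To our knowledge the general problem was open for both classes of singularities. We show that the answer is yes for $F$-purity and no for $F$-injectivity. The positive result holds for an intermediate class introduced by Enescu and Hochster \cite{EH}.

\begin{definition}
A Noetherian local ring $(A,\mm)$ of characteristic $p$ is \tbs{$F$-anti-nilpotent} if Frobenius acts injectively on $H^i_\mm(A)/N$ for every $i$ and every Frobenius stable submodule $N\se H^i_\mm(A)$.
\end{definition}

The case $N=0$ is $F$-injectivity, and $F$-pure local rings are $F$-anti-nilpotent by a theorem of Ma \cite{Ma}.

\begin{maintheorem*}
Let $X$ be a flat $V$-scheme of finite type and let $x\in X_k$. If $\OO_{X_k,x}$ is $F$-anti-nilpotent, in particular if it is $F$-pure, then $\OO_{X,x}[1/p]$ is Du Bois.
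\end{maintheorem*}

One step of the proof concerns the maps studied in Yu's paper \cite{Yu}, which follows work of Koll\'ar and Kov\'acs \cite{KK20} and of Conca and Varbaro \cite{CV}. For a family $R$ with parameter $t$, the $t$-torsion of $\Ext^\bullet(R,N)$ is read off from the maps
\begin{equation}\label{yu}
\Ext^\bullet(R/tR,N)\la\Ext^\bullet(R/t^aR,N),\qquad a\ge1.
\end{equation}
Yu shows, for families over an affine line, that these maps are injective up to degree $h$ exactly when the Ext modules are flat up to degree $h-1$. In mixed characteristic the maps \eqref{yu} can have kernels even for an $F$-pure special fiber. We show that these kernels are nevertheless determined by local cohomology (Proposition~\ref{bockstein}), where a lift of Frobenius acts. This allows us to move a cohomology class that witnesses the failure of the Du Bois property to a finite flat cover, on which it comes from $p$-adic \'etale cohomology of the special fiber. That step, Proposition~\ref{cover}, is the hardest one. By $p$-adic Hodge theory such a class cannot be a witness. Section 2 carries out this argument. Section 3 contains some consequences, among them a criterion of Fedder type for Du Bois singularities, and the following counterexample.

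\begin{counter*}
There is a finitely generated domain $A\supseteq\Z$ such that $A/2A$ is $F$-injective, while $A_\mm[1/2]$ is not Du Bois for some maximal ideal $\mm$ containing $2$.
\end{counter*}

This ring is obtained by gluing along the involution of a quadratic extension that becomes inseparable. We learned this device from Schwede and Simpson \cite{SS}, who used it to show that $F$-injectivity does not deform in equal characteristic two.

\section{Definition and properties of unit root classes}

In this section we show that unit root classes survive in the cohomology of the Du Bois complex, and that an $F$-anti-nilpotent special fiber provides many of them. Until Theorem~\ref{main} we assume that $V$ is complete. We write $\breve V$ for the completion of its maximal unramified extension, with fraction field $\breve K$ and residue field $\breve k$. For a $V$-module $N$ we put $N^\vee=\Hom_V(N,K/V)$, and $N[t^a]$ is the kernel of $t^a$ on $N$.

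\begin{remark}\label{DB}
A scheme $Z$ of finite type over a field of characteristic zero has a complex $\DB_Z\in D^b_{\mathrm{coh}}(Z)$, depending only on $Z_{\mathrm{red}}$, and a functorial map $\OO_Z\to\DB_Z$ \cite{DB}. It is \tbs{Du Bois} where this map is an isomorphism, for example where it is smooth. The construction commutes with smooth pullback and with field extension. We need two more facts.
\begin{enumerate}
\item[$1$)] If $Z'\to Z$ is finite and is an isomorphism outside a closed subscheme $Z_0\se Z$ with preimage $Z_0'$, there is an exact triangle $\DB_Z\to\DB_{Z'}\oplus\DB_{Z_0}\to\DB_{Z_0'}$ on $Z$ \cite{DB}.
\item[$2$)] If $Z$ is a reduced closed subscheme of a smooth variety $P$, the maps $\mathcal Ext^j_P(\DB_Z,\omega_P)\to\mathcal Ext^j_P(\OO_Z,\omega_P)$ are injective \cite[Theorem 3.3]{KS}. By duality, $Z$ is Du Bois wherever they are all surjective.
\end{enumerate}
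\end{remark}

\begin{definition}
Let $Y$ be a proper flat $V$-scheme. The maps of \'etale sheaves $\Z/p^m\to\OO/p^m$ induce a map $H^i_\et(Y_{\breve k},\Z_p)\to H^i(Y,\OO_Y)\otimes_V\breve V$. We call $\eta\in H^i(Y,\OO_Y)$ a \tbs{unit root class} if it lies in the $\breve V$-span of the image.
\end{definition}

The first half of the argument is a form, for singular schemes, of the classical principle that the unit root part of cohomology is transversal to the Hodge filtration \cite{Katz}. See \cite{Wu} for related results when the generic fiber is smooth.

\begin{theorem}\label{hodge}
Let $Y$ be a proper flat $V$-scheme and let $\eta\in H^i(Y,\OO_Y)$ be a unit root class. If $\eta$ maps to zero in $H^i(Y_K,\DB_{Y_K})$, then it maps to zero in $H^i(Y_K,\OO_{Y_K})$.
\end{theorem}

\begin{proof}
We replace $Y$ by its base change to $\breve V$. Let $K^a$ be an algebraic closure of $\breve K$ and let $Z=(Y_{K^a})_{\mathrm{red}}$. We use two results on the derived de Rham complex $L\Omega$.

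By Bhatt \cite{Bh}, the space $H_\dR=\varprojlim_r H^i(Y_{\breve K},L\Omega/\Fil^r)$ is the algebraic de Rham cohomology of $Y_{\breve K}$. Thus pullback to a smooth hypercover identifies $H_\dR\otimes K^a$ with Deligne's $H^i_\dR(Z)$. The kernel of the composition
$$H_\dR\la H^i(Y_{\breve K},\OO)\la H^i(Y_{\breve K},\DB)$$
is the step $\Fil^1$ of the Hodge--Deligne filtration.

Beilinson \cite{Be} considers semistable pairs $(U,\overline U)$, where $U$ is a $K^a$-variety and $\overline U$ is proper over the integers of $K^a$. They form a base of the $h$-topology. Let $\mathcal A$ be the $h$-sheafification of the Hodge completed logarithmic derived de Rham cohomology of $(U,\overline U)$ over $\breve V$. Then $H^i_\dR(Z)=H^i(Z_h,\mathcal A)\otimes\Q$, and there are maps
$$H^i_\dR(Z)\stackrel{\alpha}{\la}H^i\big(R\Gamma(Z_h,\mathcal A)\widehat\otimes\Q_p\big)\stackrel{\beta}{\longleftarrow}H^i_\et(Z,\Q_p)\otimes B^+_\dR .$$
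Here $\alpha$ is $p$-adic completion and $\beta$ is induced by the unit maps $\Z/p^m\to\mathcal A\otimes^L\Z/p^m$. He proves that $\beta$ is bijective and that $\rho=\beta^{-1}\alpha$ induces a filtered isomorphism over $B_\dR$. In particular $\rho$ is $K^a$-linear, injective, and sends $\Fil^1$ into $H^i_\et(Z,\Q_p)\otimes\Fil^1B^+_\dR$.

The complex $R\Gamma(Y,L\Omega_{Y/\breve V}/\Fil^r)$ has finitely generated cohomology, so it is $p$-adically complete. Hence the unit maps $\Z/p^m\to(L\Omega/\Fil^r)\otimes^L\Z/p^m$ on $Y_\et$ give
$$\delta\colon H^i_\et(Y_{\breve k},\Z_p)=H^i_\et(Y,\Z_p)\la H_\dR,$$
which lifts the map defining unit root classes. Let $\spe$ be the restriction from $H^i_\et(Y,\Z_p)$ to $H^i_\et(Z,\Q_p)$. We claim that
\begin{equation}\label{compat}
\rho(\delta(c))=\spe(c)\otimes1 .
\end{equation}
Let $\mathcal E$ be the $h$-sheafification of $(U,\overline U)\mapsto R\Gamma(\overline U_\et,\Z/p^m)$. The absolute integral closure of an integral scheme is irreducible with strictly henselian local rings. So every class of positive degree on $\overline U$ dies on a finite cover, hence on a semistable alteration. Thus $\Z/p^m\to\mathcal E$ is an isomorphism, and its inverse is given by restriction from $\overline U$ to $U$. The unit map defining $\beta$ factors through $\mathcal E$, by means of the unit maps on the sites $\overline U_\et$. As $Y$ is proper, $Z$ has an $h$-hypercover by semistable pairs with compatible maps $\overline U_\bullet\to Y$. The pullback of $c$ along these maps is a class in $H^i(Z_h,\mathcal E)$. It corresponds to the restriction of $c$ to $Z$, and by functoriality of the unit maps its image in the cohomology of $\mathcal A\otimes^L\Z/p^m$ is the pullback of the de Rham class of $c$. All of this holds for complexes, compatibly in $m$ and $r$. In the limit we get $\beta(\spe(c))=\alpha(\delta(c))$, which is \eqref{compat}.

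Now $\eta$ is the image of some $\zeta=\sum a_u\delta(c_u)$ with $a_u\in\breve V$, and $\zeta\in\Fil^1$ by hypothesis. So $\rho(\zeta)=\sum\spe(c_u)\otimes a_u$ lies in $H^i_\et(Z,\Q_p)\otimes\Fil^1B^+_\dR$. Since $\breve K\cap\Fil^1B_\dR^+=0$, we get $\rho(\zeta)=0$, and then $\zeta=0$.
\end{proof}

To produce unit root classes we use Dwork's lift of the Cartier operator.

\begin{notations}
Let $S=V[x_0,\dots,x_n]$ be standard graded.
\begin{itemize}
\item $F\colon S\to S$ is the $V$-algebra map $x_u\mapsto x_u^q$.
\item $\omega=S\,dx_0\cdots dx_n\cong S(-n-1)$ and $T=\omega\otimes_VK/V$.
\item $\psi\colon\omega\to\omega$ is the trace of $F$. It is $V$-linear and sends $x^\gamma\frac{dx_0\cdots dx_n}{x_0\cdots x_n}$ to $x^{\gamma/q}\frac{dx_0\cdots dx_n}{x_0\cdots x_n}$ if $q$ divides $\gamma$, and to zero otherwise.
\end{itemize}
Submodules of graded modules are understood to be graded.
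\end{notations}

\begin{definition}
A \tbs{$\psi$-module} is a graded $S$-module $N$ with a $V$-linear map $\psi\colon N\to N$ such that $\psi(F(g)\sigma)=g\psi(\sigma)$ and $\psi(N_d)\se N_{d/q}$, and which is a union of finitely generated $\psi$-stable submodules killed by powers of $t$. Note that $\psi$ takes submodules to submodules. We say that $N$ is \tbs{locally nilpotent} if each finitely generated submodule is killed by a power of $\psi$, and \tbs{bounded} if $N/G$ is locally nilpotent for some finitely generated $\psi$-stable $G$. A finitely generated submodule $P$ is \tbs{periodic} if $\psi^r(P)=P$ for some $r\ge1$.
\end{definition}

\begin{remark}\label{examples}
Boundedness passes to stable submodules, quotients and extensions. If $\bb$ is a homogeneous ideal containing $t$, then $F(\bb)\se\bb$. As $F$ is flat, $\psi$ acts on the finitely generated modules $\Ext^j_S(S/\bb^r,T)=\Ext^{j+1}_S(S/\bb^r,\omega)$. Under local duality this action is dual to that of $F$ on the local cohomology of $S/\bb^r$. Passing to the limit with $\bb=(I,t)$, we see that $H^j_I(T)$ is a $\psi$-module for every homogeneous ideal $I$. The same holds for $H^j_I(\omega/t^a\omega)$.

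On modules killed by $t$, the map $\psi$ commutes with localization. With $\overline S=S/tS$ and $\overline I=I\overline S$, the map
$$\Ext^j_{\overline S}(\overline S/\overline I,\omega/t\omega)\la H^j_I(\omega/t\omega)=\varinjlim_e\Ext^j_{\overline S}(\overline S/\overline I^{[q^e]},\omega/t\omega)$$
has locally nilpotent kernel and cokernel. Indeed, on the source and on the $e$-th term of the limit, $\psi^e$ factors through the natural map between them. So $H^j_I(\omega/t\omega)$ is bounded. By induction so is $H^j_I(\omega/t^a\omega)$, and hence so is its quotient $H^j_I(T)[t^a]$.
\end{remark}

The next lemma is the usual contraction argument for Cartier operators (compare \cite{An}).

\begin{lemma}\label{finite}
A bounded $\psi$-module has finitely many periodic submodules. If $N$ is a finitely generated submodule of any $\psi$-module, then $\psi^e(N)$ is periodic for $e\gg0$.
\end{lemma}

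\begin{proof}
If $N$ is generated by elements $\sigma$ of degree at most $b$, then $\psi(N)$ is generated by the $\psi(x^\gamma\sigma)$ with $0\le\gamma_u<q$. These have degree at most $(b+(q-1)(n+1))/q$. So $\psi^e(N)$ is generated in degrees at most $n+1$ for $e\gg0$, and the same holds for periodic submodules. A finitely generated module $G$ killed by a power of $t$ has finitely many elements in these degrees. For the first assertion take $G$ as in the definition of boundedness, since it contains all periodic submodules. For the second take a stable $G$ containing $N$.
\end{proof}

Thus $\psi^e(N)$ does not depend on $e$ when $e$ is sufficiently divisible. We call this periodic module $N^\natural$. For an arbitrary submodule we define $N^\natural$ as the union over its finitely generated submodules. The operation $\natural$ is idempotent and commutes with sums, with $t$ and with $\psi$. We call a submodule $C$ \tbs{closed} if, for finitely generated $N$, we have $N\se C$ if and only if $N^\natural\se C$.

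The hypothesis of the main theorem will be used in the following form.

\begin{lemma}\label{anti}
Let $(A,\mm)$ be an $F$-anti-nilpotent local ring essentially of finite type over $k$, and let $A'$ be the localization of $A[z_1,z_2]$ at $\mm A[z_1,z_2]$. Let $D$ be a cohomology module of the dualizing complex of $A'$, with Cartier operator $\kappa$. Then for all $r\ge1$ the pair $(D,\kappa^r)$ has no nonzero nilpotent subquotient.
\end{lemma}

\begin{proof}
$F$-anti-nilpotency deforms \cite[Theorem 4.2]{MQ}, so it holds for $A[z_1,z_2]_{(\mm,z_1,z_2)}$. Matlis duality gives the assertion for this ring and $r=1$. It passes to the localization $A'$, by contracting stable submodules.

For general $r$ we use two facts on finitely generated Cartier modules \cite[Sections 2 and 4]{BB}: the iterated images of the operator stabilize, and the submodules on which it is surjective satisfy the descending chain condition. By the case $r=1$, the pair $(D,\kappa)$ has finite length. The assertion is preserved by extensions and quotients, so we may assume that $(D,\kappa)$ is simple with $\kappa\ne0$. The submodules killed by powers of $\kappa$ then add up to a nilpotent stable submodule, so they are zero. Choose $N\neq 0$ minimal with $\kappa^r(N)=N$. As $\kappa$ permutes the submodules fixed by $\kappa^r$, each $\kappa^u(N)$ is also minimal. A nonzero $\kappa^r$-stable submodule of $\kappa^u(N)$ has nonzero stable image, so it is all of $\kappa^u(N)$. Hence $D=\sum_{u<r}\kappa^u(N)$ is a sum of simple $\kappa^r$-modules that are not nilpotent.
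\end{proof}

\begin{notations}\label{setting}
Until Theorem~\ref{main} we fix a $V$-flat graded ring $R=S/I$ and a homogeneous prime $\pp\supseteq(I,t)$ with $\dim S/\pp\ge2$. We put $X=\Proj R$ and
$$D^j=\Ext^j_S(R,\omega/t\omega)=\Ext^j_{S/tS}(R/tR,\omega/t\omega),\qquad \mathcal D^j=H^j_I(\omega/t\omega).$$
We assume:
\begin{itemize}
\item[$(*)$] for all $j$ and all $r\ge1$, the pair $(D^j_\pp,\psi^r)$ has no nonzero nilpotent subquotient.
\end{itemize}
A statement holds \emph{at $\pp$} if it holds after localizing at $\pp$. Let $Z^j_a$ be the image of $\Ext^j_S(R,\omega/t^a\omega)\to D^j$. Let $B_a^j$ be the kernel of the map $D^j\to\Ext^j_S(R,\omega/t^a\omega)$ induced by $t^{a-1}$. We define $\mathcal Z^j_a,\mathcal B^j_a\se\mathcal D^j$ in the same way, with $H^j_I(-)$ in place of $\Ext^j_S(R,-)$.
\end{notations}

\begin{remark}
By Rees's lemma $\Ext^j_S(R,\omega/t^a\omega)\cong\Ext^{j+1}_S(R/t^aR,\omega)$. Under this isomorphism the $B^j_a$ are the kernels of the maps \eqref{yu} for $N=\omega$, so their vanishing is fiber-fullness in the sense of \cite{Yu}. They need not vanish here. For the Stanley--Reisner ring of the real projective plane over $\Z_2$, the special fiber is $F$-pure and only the generic fiber is Cohen--Macaulay. Such Bockstein phenomena are studied in \cite{SW}. The next proposition is our substitute for fiber-fullness.
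\end{remark}

\begin{proposition}\label{bockstein}
At $\pp$ the map $D^j\to\mathcal D^j$ is injective, and
$$Z^j_a=D^j\cap\mathcal Z^j_a,\qquad B^j_a=D^j\cap\mathcal B^j_a$$
for all $j$ and $a$. Consequently $\Ext^j_S(R,T)\to H^j_I(T)$ is injective at $\pp$.
\end{proposition}

\begin{proof}
We work at $\pp$ and treat all $j$ at once. By Remark~\ref{examples} and $(*)$, we have $D\se\mathcal D$ with locally nilpotent quotient. The equalities are trivial for $a=1$. Assume them for $a$. Then $E_a=Z_a/B_a$ is a $\psi$-stable submodule of $\mathcal E_a=\mathcal Z_a/\mathcal B_a$ with locally nilpotent quotient.

These are the $a$-th pages of two Bockstein spectral sequences. So $\mathcal E_a$ has a differential $\partial$ with kernel $\mathcal Z_{a+1}/\mathcal B_a$ and image $\mathcal B_{a+1}/\mathcal B_a$, and it restricts to a differential of $E_a$ with kernel $Z_{a+1}/B_a$ and image $B_{a+1}/B_a$. This gives the first equality for $a+1$. Moreover $\partial$ commutes with $\psi$, because $\psi$ acts compatibly on all the $H^j_I(\omega/t^a\omega)$. Therefore $\partial E_a$ is $\psi$-stable and $\partial\mathcal E_a/\partial E_a$ is locally nilpotent. The latter contains $(D\cap\mathcal B_{a+1})/B_{a+1}$, which is then zero by $(*)$.

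Finally, $\Ext^j_S(R,T)[t]=D^j/\bigcup_aB^j_a$ injects into $H^j_I(T)[t]=\mathcal D^j/\bigcup_a\mathcal B^j_a$. This proves the last assertion, since every element of $\Ext^j_S(R,T)$ is killed by a power of $t$.
\end{proof}

\begin{notations}\label{modules}
We now fix $j$, put $E=\Ext^j_S(R,\omega)$, and fix a submodule $E'\se E$ such that $E/E'$ is $V$-flat and nonzero at $\pp$. There are inclusions $E'\otimes K/V\se E\otimes K/V\se\Ext^j_S(R,T)$. We write
\begin{itemize}
\item $H=H^j_I(T)$;
\item $M'\se M''\se M$ for the images of these three modules in $H$;
\item $W\se H[t]$ for the image of $D^j$;
\item $\gr_aN=t^{a-1}N\cap H[t]$ for a submodule $N\se H$.
\end{itemize}
By Proposition~\ref{bockstein}, at $\pp$ we have $M\cap H[t]=W$ and $M'\ne M''$.
\end{notations}

The module $W$ is stable under $\psi$, but in general $M$ is not. The next lemma gets around this.

\begin{lemma}\label{closed}
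There is a closed submodule $C\se H$ with the following properties.
\begin{enumerate}
\item[$1$)] $M\cap C\se M'$ at $\pp$.
\item[$2$)] If $P\se H$ is periodic and $P\se M'+C$ at $\pp$, then $P\se C$.
\item[$3$)] There are only finitely many modules $P+C$ with $P$ periodic and $tP\se C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{recur}
N\se N^\natural\ \text{ at $\pp$, for every submodule } N\se W.
\end{equation}
Indeed, let $r$ be a common period of the periodic submodules of $W$. Then $\big(\sum_{u\ge0}\psi^{ru}(N)\big)/N^\natural$ is nilpotent for $\psi^r$, so it vanishes at $\pp$ by $(*)$.

Call a submodule $C\se H$ \emph{tight} if $W\cap\gr_aC=\gr_a(M\cap C)$ at $\pp$ for all $a\ge1$. The inclusion $\supseteq$ always holds. Consider the closed tight submodules satisfying $1$). The sum of all $N$ with $N^\natural=0$ is one of them, because by \eqref{recur} it meets $W$, and hence $M$, trivially at $\pp$. The three conditions pass to unions of chains, so there is a maximal such $C$.

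Let $P$ be as in $2$) and put $C_1=C+P$. At $\pp$ we have $C_1=C+(M\cap C_1)$ and $M\cap C_1\se M'$. We check that $C_1$ is tight, working at $\pp$. Let $w\in W\cap\gr_aC_1$, and write $w=t^{a-1}(m+c)$ with $m\in M\cap C_1$ and $c\in C$. Suppose that $t^bm=0$ with $b>a$. Then $t^{b-1}m=-t^{b-1}c$ lies in $W\cap\gr_bC$, so it equals $t^{b-1}m_1$ with $m_1\in M\cap C$. Replacing $(m,c)$ by $(m-m_1,c+m_1)$ lowers $b$. So we may assume $t^am=0$. Then $t^{a-1}c=w-t^{a-1}m$ lies in $W\cap\gr_aC=\gr_a(M\cap C)$, and therefore $w\in\gr_a(M\cap C_1)$.

Let $C_2$ be the sum of all $N$ with $N^\natural\se C_1$. It is closed and contains $C_1$. If $w=t^{a-1}\sigma\in W$ with $\sigma\in C_2$ homogeneous, then $(Sw)^\natural=t^{a-1}(S\sigma)^\natural\se\gr_aC_1$. So by \eqref{recur} we have at $\pp$
$$\gr_a(M\cap C_2)\se W\cap\gr_aC_2= W\cap\gr_aC_1=\gr_a(M\cap C_1).$$
Hence $C_2$ is tight. By induction on the power of $t$ that kills an element, it also follows that $M\cap C_2=M\cap C_1\se M'$ at $\pp$. Maximality gives $C_2=C$, which proves $2$).

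The modules $(\gr_aC)^\natural\se\gr_aC$ form a decreasing chain. By Lemma~\ref{finite} applied to $H[t]$, this chain is constant from some index $a_0$ on. Let $P$ be periodic with $tP\se C$ and $t^{a+1}P=0$, where $a\ge a_0$. Then $t^aP$ is a periodic submodule of $\gr_aC$, so it lies in $(\gr_{a+1}C)^\natural\se t^aC$. Changing the generators of $P$ by elements of $C$, we get a finitely generated $N\se H[t^a]$ with $P+C=N+C$. Then also $P+C=N^\natural+C$. Repeating this, we may assume $P\se H[t^{a_0}]$, and $3$) follows from Lemma~\ref{finite}.
\end{proof}

Put $i=n-j$. The flat module $E/E'$ has fibers of dimension at least $\dim S/\pp\ge2$, while $\dim (E\otimes K)\le n+1-j$. So $i\ge1$, and graded local duality gives
$$H^i(X,\OO_X(-\ell))=\big(\Ext^j_S(R,T)_\ell\big)^\vee .$$
Restriction to $E_\ell\otimes K/V$ defines a pairing $H^i(X,\OO_X(-\ell))\times E_\ell\to V$, which becomes Serre duality over $K$. We come to the central step.

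\begin{proposition}\label{cover}
There are an integer $\ell>0$, a power $Q$ of $q$, a form $h\in S_{(Q-1)\ell}$ and a class $\xi\in H^i(X,\OO_X(-\ell))$ with the following properties.
\begin{enumerate}
\item[$1$)] $\xi$ pairs to zero with $E'_\ell$ but not with $E_\ell$.
\item[$2$)] Let $Y=\Proj R[y]/(y^Q-hy)$ with $\deg y=\ell$, so that $Y$ is finite over $X$ with $\OO_Y=\bigoplus_{u=0}^{Q-1}\OO_X(-u\ell)\,y^u$. Then $\xi y\in H^i(Y,\OO_Y)$ is a unit root class.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the class $\xi$.} Let $C$ be as in Lemma~\ref{closed}. Choose periodic modules $P_1,\dots,P_c\not\se C$ that represent the modules $P+C\ne C$ in part $3$) of that lemma. Choose also a finitely generated $P_0\se M''$ that is not contained in $M'$ at $\pp$. By parts $1$) and $2$) of the lemma, the images $P_u^*$ of $P_0,\dots,P_c$ in $H/(M'+C)$ are nonzero at $\pp$. Since $\dim S/\pp\ge2$, there is $\ell>0$ such that each $(P_u^*)_\ell$ has more than $c+1$ elements.

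In the dual of the finite module $\sum_u(P^*_u)_\ell$, the annihilators of the $(P^*_u)_\ell$ are $c+1$ subgroups of index greater than $c+1$. They do not cover it. As $K/V$ is injective, we obtain a $V$-linear map
$$\lambda\colon (H/C)_\ell\la K/V$$
that is zero on $M'_\ell$ and nonzero on every $(P_u)_\ell$. Its restriction to $\Ext^j_S(R,T)_\ell$ is a class $\xi$ satisfying $1$).

\emph{Step 2: the form $h$ modulo $t$.} Let $L$ be the image of $M_\ell$ in $H/C$. Then $L^\vee$ is finitely generated over $V$, and $L^\vee/tL^\vee=L[t]^\vee$. In particular $L[t]$ is finite, so it lies in $H[t^b]/C[t^b]$ for some $b$. Let $r$ be a common period of the periodic submodules of $H[t^b]$. Then $(\psi^rN)^\natural=N^\natural$ for $N\se H[t^b]$. As $C$ is closed, $C[t^b]$ is $\psi^r$-stable. Let $G\se H[t^b]/C[t^b]$ be the smallest $\psi^r$-stable submodule containing $L[t]$. It is finitely generated and killed by $t$.

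Let $e$ be a sufficiently divisible multiple of $r$, with $Q=q^e\ge3$. For each of the finitely many nonzero $\sigma\in G_\ell$, with lift $\tilde\sigma\in H[t^b]$, the module $\psi^e(S\sigma)$ is the image of $(S\tilde\sigma)^\natural$. Since $C$ is closed, it is the image of one of $P_1,\dots,P_c$. So $\lambda(\psi^e(g\sigma))\ne0$ for some $g\in S_{(Q-1)\ell}$. In other words,
\begin{equation}\label{onto}
S_{(Q-1)\ell}\la G_\ell^\vee,\qquad g\longmapsto\big(\sigma\mapsto\lambda(\psi^e(g\sigma))\big),\qquad\text{is surjective.}
\end{equation}
In particular there is $h_1\in S_{(Q-1)\ell}$ with
\begin{equation}\label{fixed}
\lambda(\psi^e(h_1\sigma))=\lambda(\sigma)\qquad\text{for all }\sigma\in G_\ell .
\end{equation}

\emph{Step 3: a linear form $d$ on local cohomology.} Put $f=y^Q-h_1y$ and $\bb=(I,f,t)\se S[y]$, and extend $F$ by $F(y)=y^q$. For a graded $t$-power torsion $S$-module $N$ put
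$$N^f=\big(N[y]_f/N[y]\big)\,dy .$$
This functor is exact because $f$ is monic, and it depends only on $f$ modulo $t$. We have $H^f=H^{j+1}_\bb(T[y]\,dy)$. The operator $\psi$ of Remark~\ref{examples}, now for $S[y]$, acts on it by
$$\psi\Big(\frac{\sigma y^{u-1}dy}{F(f)^m}\Big)=\frac{\psi(\sigma)\,y^{u/q-1}dy}{f^m},$$
where the right side is zero unless $q$ divides $u$. The degree zero part $(H^f)_0$ is a union of finite $\psi$-stable sets. So $\varepsilon(\tau)=\psi^{e'}(\tau)$, for $e'$ sufficiently divisible depending on $\tau$, defines an idempotent $V$-linear operator on it. It preserves $(C^f)_0$, because each $C[t^a]$ is stable under a power of $\psi$. So $\varepsilon$ acts on $((H/C)^f)_0$.

We give $y$ and $dy$ weight $1$ in $\Z/(Q-1)$. Then $f$ has weight $1$, and $\psi^e$ and $\varepsilon$ preserve weights. For $h\in S_{(Q-1)\ell}$ congruent to $h_1$ modulo $t$, define
$$\theta_h\colon (H/C)_\ell\la((H/C)^f)_0,\qquad\theta_h(\sigma)=\frac{\sigma y^{Q-2}dy}{y^Q-hy}.$$
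This map is injective, with image of weight $-1$. Choose $\mu\colon((H/C)^f)_0\to K/V$ that is zero in the other weights and satisfies $\mu\theta_{h_1}=\lambda$. Put $d=\mu\varepsilon$.

For $\sigma\in G_\ell$ and $g\in S_{(Q-1)\ell}$ we have in $G^f$
$$\psi^e(\theta_{h_1}(\sigma))=\theta_{h_1}(\psi^e(h_1\sigma)),\qquad\psi^e\Big(\frac{g\sigma y^{Q-1}dy}{f^2}\Big)=\theta_{h_1}(\psi^e(g\sigma)).$$
To see this, write both fractions with denominator $f^Q\equiv F^e(f)$. The numerators become
$$\sigma y^{2Q-3}(y^{Q-1}-h_1)^{Q-1}dy\qquad\text{and}\qquad g\sigma y^{2Q-3}(y^{Q-1}-h_1)^{Q-2}dy.$$
In the binomial expansions the exponents of $y$ are $(Q-1)(u+2)-1$ with $0\le u\le Q-1$. Only $u=Q-2$ survives $\psi^e$, and its coefficients modulo $p$ are $h_1\sigma$ and $g\sigma$. Iterating $\psi^e$ and using \eqref{fixed}, we conclude that
\begin{equation}\label{values}
d(\theta_{h_1}(\sigma))=\lambda(\sigma),\qquad d\Big(\frac{g\sigma y^{Q-1}dy}{f^2}\Big)=\lambda(\psi^e(g\sigma))\qquad(\sigma\in G_\ell).
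\end{equation}

\emph{Step 4: the form $h$.} Let $\Phi(h)\in L^\vee$ be the restriction of $d\theta_h$ to $L$. We solve the equation $\Phi(h)=\lambda|_L$. By \eqref{values}, $h_1$ is a solution modulo $tL^\vee$. Suppose that $\lambda|_L-\Phi(h_m)=t^m\nu$ with $\nu\in L^\vee$. By \eqref{onto} there is $g$ with $\lambda(\psi^e(g\sigma))=\nu(\sigma)$ for all $\sigma\in L[t]$. Put $h_{m+1}=h_m+t^mg$. Then $\Phi(h_{m+1})-\Phi(h_m)=t^m\nu'$, where
$$\nu'(\sigma)=d\Big(\frac{g\sigma y^{Q-1}dy}{(y^Q-h_my)(y^Q-h_{m+1}y)}\Big).$$
By \eqref{values}, $\nu'$ and $\nu$ agree on $L[t]$. So $h_{m+1}$ is a solution modulo $t^{m+1}L^\vee$. Let $h=\lim h_m$. The same formula for differences gives $\Phi(h)\equiv\Phi(h_m)$ modulo $t^mL^\vee$ for all $m$. Hence $\Phi(h)=\lambda|_L$.

\emph{Step 5: the class $\xi y$ is a unit root class.} Let $Y$ be defined by this $h$, and let $Y_r=\Proj S[y]/\bb^r$ for $r\ge1$. By local duality over $S[y]$, the form $d$ on $(H^f)_0$ defines a class $\eta\in H^i(Y,\OO_Y)$ and compatible classes $\eta_r\in H^i(Y_r,\OO_{Y_r})$. The classes $\eta$ and $\eta_m$ agree on $Y\otimes V/t^m$. Since $d=d\varepsilon$, each $\eta_r$ is fixed by a power of $F$.

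The dual of $H^i(Y,\OO_Y)$ is spanned by the elements $\sigma y^udy/(y^Q-hy)$ of degree zero with $\sigma\in\Ext^j_S(R,T)$ and $0\le u<Q$. The pairing is given, up to a sign convention, by the residue in $y$. The form $d$ kills these elements unless $u=Q-2$, so $\eta$ has weight $1$. As $y^{Q-1}dy/(y^Q-hy)$ has residue $1$, Step 4 says that $\eta=\xi y$.

Let $\varphi$ be the tensor product of $F$ with the Frobenius automorphism of $\breve V$ over $V$. It lifts the $q$-th power map, so it acts on the sheaves $\OO_{m,r}=\OO_{Y_r\otimes\breve V}/t^m$ on the \'etale site of $Y_{\breve k}$. For fixed $m$, the sequence
$$0\la V/t^m\la\OO_{m,r}\xrightarrow{\ \varphi-1\ }\OO_{m,r}\la0$$
is exact as a sequence of pro-objects in $r$. For $m=1$ it is the Artin--Schreier sequence. The general case follows by induction, since $0\to\OO_{1,r}\to\OO_{m,r}\to\OO_{m-1,r}\to0$ is pro-exact by the Artin--Rees lemma. Hence for $r\gg m$ every $\varphi$-invariant class in $H^i(\OO_{m,r})$ restricts, on $Y\otimes\breve V/t^m$, to a class coming from $H^i_\et(Y_{\breve k},V/t^m)$.

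The $F$-orbit of $\eta_r$ spans a finite $V$-module on which $F$ is bijective. By Lang's theorem, $\eta_r$ is a $\breve V$-linear combination of $\varphi$-invariant classes. So for every $m$, the reduction of $\eta$ modulo $t^m$ lies in the $\breve V$-span of the image of $H^i_\et(Y_{\breve k},V/t^m)$. These groups are finite, so they satisfy the Mittag-Leffler condition and may be replaced by their limit $H^i_\et(Y_{\breve k},\Z_p)\otimes V$. Thus $\eta$ lies in the $t$-adic closure of the $\breve V$-span of the image of $H^i_\et(Y_{\breve k},\Z_p)$. This span is closed, being a submodule of a finitely generated $\breve V$-module.
\end{proof}

We no longer assume that $V$ is complete.

\begin{theorem}\label{main}
Let $X$ be a flat $V$-scheme of finite type and let $x\in X_k$. If $\OO_{X_k,x}$ is $F$-anti-nilpotent, in particular if it is $F$-pure, then $\OO_{X,x}[1/p]$ is Du Bois.
\end{theorem}

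\begin{proof}
Completing $V$ does not change the special fiber and gives a faithfully flat extension of $\OO_{X,x}$. By Remark~\ref{DB} we may therefore assume that $V$ is complete. The ring $A=\OO_{X_k,x}$ is $F$-injective, hence reduced, and so $\OO_{X,x}$ is reduced. We may assume that $X$ is reduced and affine.

We now replace $X$ by a projective closure $\Proj R$ of $X\times\mathbb A^1$, with $R=S/I$ reduced and flat, and $x$ by the generic point of $x\times\mathbb A^1$. By Remark~\ref{DB} it suffices to prove the conclusion there. The homogeneous prime $\pp$ of the new point satisfies $\dim S/\pp\ge2$, and $(R/tR)_\pp$ is the ring $A'$ of Lemma~\ref{anti}. Modulo $t$ the map $\psi$ is an iterate of the Cartier operator, so $(*)$ holds.

Suppose that the conclusion fails. By Remark~\ref{DB} there is $j$ such that the map of sheaves on $\mathbb P^n_K$
$$\mathcal Ext^j(\DB_{X_K},\omega_{\mathbb P^n_K})\la\mathcal Ext^j(\OO_{X_K},\omega_{\mathbb P^n_K})$$
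is not surjective at some point specializing to $x$. The target is the sheaf associated with $E\otimes K$, where $E=\Ext^j_S(R,\omega)$. Let $E'\se E$ be generated by the homogeneous elements that define sections of twists of the image. Then $E/E'$ is $V$-flat and nonzero at $\pp$, as in Notations~\ref{modules}. Let $\ell$, $\xi$ and $Y$ be given by Proposition~\ref{cover}.

The Serre dual of the map $H^i(X_K,\OO(-\ell))\to H^i(X_K,\DB_{X_K}(-\ell))$ has image contained in $E'_\ell\otimes K$. So $\xi$ is nonzero in the first group and zero in the second. The composition of $y\colon\OO_{X_K}(-\ell)\to\OO_{Y_K}$ with $\OO_{Y_K}\to\DB_{Y_K}$ factors through $\DB_{X_K}(-\ell)$, by functoriality. Hence the unit root class $\xi y$ is nonzero in $H^i(Y_K,\OO_{Y_K})$ and zero in $H^i(Y_K,\DB_{Y_K})$. This contradicts Theorem~\ref{hodge}.
\end{proof}

\section{Applications}

We now draw some consequences of Theorem~\ref{main}, and then show that its hypothesis cannot be weakened to $F$-injectivity. The first consequence certifies the Du Bois property by computing one colon ideal over $\F_p$.

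\begin{corollary}
Let $I\se(x_1,\dots,x_n)$ be an ideal of $\Z[x_1,\dots,x_n]$, let $p$ be a prime that is a nonzerodivisor modulo $I$, and let $J$ be the image of $I$ in $\F_p[x_1,\dots,x_n]$. If
$$J^{[p]}:J\not\se(x_1^p,\dots,x_n^p),$$
then $\Q[x_1,\dots,x_n]/(I)$ is Du Bois at the origin. If moreover $I$ is homogeneous, this ring is Du Bois everywhere.
\end{corollary}

\begin{proof}
By Fedder's criterion \cite{Fe}, the condition says that the fiber at $p$ is $F$-pure at the origin. So Theorem~\ref{main} applies with $V=\Z_{(p)}$. In the homogeneous case the non-Du Bois locus is a closed cone that misses the origin, so it is empty.
\end{proof}

In the next statement, unlike in \cite{ST}, the canonical divisor is constrained only on the generic fiber.

\begin{corollary}
In the situation of Theorem~\ref{main}, suppose that $\OO_{X,x}[1/p]$ is normal with Cartier canonical divisor. Then it is log canonical.
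\end{corollary}

\begin{proof}
A normal Du Bois variety with Cartier canonical divisor is log canonical \cite[Theorem 3.6]{Ko}.
\end{proof}

For isolated singularities, $F$-injectivity does suffice.

\begin{corollary}\label{isolated}
Let $X$ be a flat $V$-scheme of finite type and let $x\in X_k$ be a closed point. If $\OO_{X_k,x}$ is equidimensional, $F$-injective and regular on the punctured spectrum, then $\OO_{X,x}[1/p]$ is Du Bois.
\end{corollary}

\begin{proof}
Such a ring is $F$-anti-nilpotent. This is known to experts, and we include the argument. Pass to the completion, and let $D$ be a cohomology module of its dualizing complex. The Cartier operator $\kappa$ is surjective on $D$, and we must show that $\kappa(N)=N$ for every stable $N\se D$. A stable quotient of $D$ of finite length is a finite set, so $\kappa$ is bijective on it. This settles every $D$ except the canonical module, which is torsion-free.

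In that case let $N_0=\kappa^e(N)$ for $e\gg0$. Let $N'\se D$ consist of the elements that vanish at all minimal primes in the support of $N$. It is stable and $N\cap N'=0$. A stable submodule of the canonical module of a regular domain is zero or everything, so $D/(N_0+N')$ has finite length. The nilpotent module $N/N_0$ embeds in it, hence $N=N_0$.
\end{proof}

The counterexample rests on the fact that the coinvariants of an involution agree with its invariants over $\Q$, but not over $\F_2$.

\begin{notations}\label{construction}
Let $B=\Z[s,s',z]$, and let $\tau$ be the involution exchanging $s$ and $s'$. Put $v=s+s'$, $w=ss'$ and $\Lambda=B^\tau=\Z[v,w,z]$. Then $B=\Lambda\oplus\Lambda s$ and
$$(1-\tau)(\lambda+\mu s)=\mu(2s-v)\qquad(\lambda,\mu\in\Lambda).$$
The $\Lambda$-submodule
$$J=(z,v^2)\Lambda\oplus(z,v)\Lambda s=(z,v^2)B+\Lambda vs$$
is closed under multiplication and under $\tau$. So
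$$R=\{(\lambda,b)\in\Lambda\times B: b-\lambda\in J\}=\Lambda\oplus J$$
is a finite $\Lambda$-algebra on which $\tau$ acts. Its ring of invariants is $R^\tau=\Lambda\times_{\Lambda_0}\Lambda$, where $\Lambda_0=\Lambda/(z,v^2)$. We put $C=R/(1-\tau)R$.

A finitely generated module with a Frobenius action over a finitely generated $\F_2$-algebra will be called \emph{$F$-injective} if Frobenius is injective on all its local cohomology modules at maximal ideals. This is unaffected by finite restriction of scalars.
\end{notations}

\begin{remark}\label{kernel}
Let $0\to N'\to N\to N''\to0$ be an exact sequence compatible with Frobenius. Suppose that $N$ and $N''$ are $F$-injective, and that $N$ has depth greater than $\dim N''$ at every maximal ideal. Then $N'$ is $F$-injective, because $H^i_\mm(N')$ is an extension of $H^i_\mm(N)$ by $H^{i-1}_\mm(N'')$.
\end{remark}

\begin{lemma}\label{coinv}
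The module $C$ is $\Z$-flat, and $C/2C$ is $F$-injective.
\end{lemma}

\begin{proof}
Put $C_J=J/(1-\tau)J$ and $C_B=B/(1-\tau)B$, and let a bar denote reduction modulo $2$. We have $C=\Lambda\oplus C_J$ as $\Lambda$-modules, compatibly with Frobenius modulo $2$. So it suffices to treat $C_J$.

The element $\mu(2s-v)$ lies in $J$ exactly when $\mu\in(z,v)$. Hence $J\cap(1-\tau)B=(1-\tau)J$, and $C_J\se C_B$. The module $C_B$ is isomorphic to the ideal $(2,v)$ of $\Lambda$, so $C_J$ is $\Z$-flat. The quotient $C_B/C_J$ is generated over $\Z[w]$ by $1,v,s$, with the single relation $v=2s$. It is therefore free, and we get an exact sequence compatible with Frobenius
\begin{equation}\label{CJ}
0\la\overline{C}_J\la\overline{C}_B\la\overline B/(z,v)\overline B=\F_2[s]\la0 .
\end{equation}
Since $\overline C_B=\overline B/v\overline\Lambda$, there is another such sequence
$$0\la\overline\Lambda/v\overline\Lambda\la\overline C_B\xrightarrow{\ 1+\tau\ }v\overline\Lambda\la0 .$$
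The first term is a regular ring of dimension $2$. The last is free over $\overline\Lambda$, and is $F$-injective by Remark~\ref{kernel} applied to $\overline\Lambda\to\overline\Lambda/v\overline\Lambda$. So the only local cohomology modules of $\overline C_B$ at a maximal ideal $\mm$ are $H^2_\mm(\overline\Lambda/v\overline\Lambda)$ and $H^3_\mm(v\overline\Lambda)$. Thus $\overline C_B$ is $F$-injective of depth at least $2$, and Remark~\ref{kernel} applies to \eqref{CJ}.
\end{proof}

\begin{theorem}\label{counter}
There is a finitely generated domain $A\supseteq\Z$ such that $A/2A$ is $F$-injective, while $A_\mm[1/2]$ is not Du Bois for some maximal ideal $\mm$ containing $2$.
\end{theorem}

\begin{proof}
We use Notations~\ref{construction}. Choose a surjection $\phi\colon P\to R$ from a polynomial ring over $\Z$ in at least four variables. Consider the subrings of $P\times P$
$$U=\{(g_1,g_2):\phi(g_1)=\phi(g_2)\},\qquad U'=\{(g_1,g_2):\phi(g_1)=\tau\phi(g_2)\}.$$
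They are finitely generated. The ring $U_0=U\cap U'$ is the preimage of $R^\tau$ under each of the surjections $U\to R$ and $U'\to R$, so $U$ and $U'$ are finite over it. Choose a surjection $\Gamma\to U\times U'$ from a polynomial ring over $\Z$ with more variables than $P$. Let $A\se\Gamma$ be the preimage of the diagonal copy of $U_0$. Then $\Gamma$ is finite over $A$, so $A$ is a finitely generated domain by the Artin--Tate lemma.

The map $(g_1,g_2)\mapsto\phi(g_1)-\phi(g_2)$ identifies $(P\times P)/U$ with $R$, and it takes $U'$ onto $(1-\tau)R$. So the difference of the two ring maps $\Gamma\to P\times P$ fits into an exact sequence of finite $A$-modules
$$0\la A\la\Gamma\la P\times P\la C\la0 .$$
By Lemma~\ref{coinv} it remains exact modulo $2$, where it is compatible with Frobenius. Since $\dim C/2C=3$, Lemma~\ref{coinv} and two applications of Remark~\ref{kernel} show that $A/2A$ is $F$-injective.

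Let $\qq$ be the kernel of the surjection $A\to R^\tau\to\Lambda/(z,v)=\Z[w]$. It is contained in a maximal ideal $\mm$ with $2\in\mm$. So it remains to show that $A_\qq$ is not Du Bois. For a finite $A$-algebra $N$, let $\chi(N)$ be the alternating sum of the $A_\qq$-lengths of the cohomology of the cone of $N\otimes\Q\to\DB_{N\otimes\Q}$ at $\qq$, when these lengths are finite. It is zero for the smooth algebras $\Gamma$, $P$ and $\Lambda$. It is defined for $R$, which is smooth outside the locus $z=v=0$. Also $\chi(\Lambda_0)=-1$, since the cone is the nilradical of $\Q[w,v]/(v^2)$ placed in degree $-1$.

By Remark~\ref{DB}, $\chi(N_1\times_{N_3}N_2)=\chi(N_1)+\chi(N_2)-\chi(N_3)$ whenever $N_1\to N_3$ is surjective and the right side is defined. We apply this to $R^\tau$, $U$, $U'$, $U_0=U\times_RR^\tau$ and $A=\Gamma\times_{U\times U'}U_0$. It gives
$$\chi(R^\tau)=1,\qquad\chi(U)=\chi(U')=-\chi(R),\qquad\chi(U_0)=1-2\chi(R),$$
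and finally $\chi(A)=\chi(U_0)-\chi(U)-\chi(U')=1$. Hence $A_\qq$ is not Du Bois.
\end{proof}

\begin{remark}
By Theorem~\ref{main}, the ring $A/2A$ is not $F$-anti-nilpotent at $\mm$. The cause is visible in \eqref{CJ}. The ring $A$ acts on $\F_2[s]$ through $\F_2[w]=\F_2[s^2]$, and Frobenius is zero on the quotient $\F_2[s]/\F_2[s^2]$.
\end{remark}

The ring $A/2A$ is not Cohen--Macaulay, and its construction uses $p=2$. We do not know whether a Cohen--Macaulay $F$-injective special fiber forces the generic fiber to be Du Bois, and we have no counterexample at an odd prime.

\end{document}
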